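# Non-smoothable projective planes, and nonorientable surfaces of every genus, in the 4-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed nonorientable surface has infinitely many locally flat embeddings in $S^4$ that are not equivalent to smooth embeddings. In particular, there are non-smoothable projective planes and Klein bottles in $S^4$. Examples were previously known only in nonorientable genus at least 9. We also construct non-smoothable 2-spheres in $\mathbb{CP}^2$.

## 1. Introduction

Call a locally flat surface in a smooth 4-manifold *smoothable* if a homeomorphism of the 4-manifold carries it to a smooth surface. A non-smoothable surface is, in particular, not isotopic to a smooth one. Problem 4.32 of the K3 list [K3] asks whether $S^4$ contains a locally flat closed surface that is not isotopic to a smooth one.

**Previous results.** Conway and Galvin [CG] constructed the first examples, in every nonorientable genus $h\ge 9$. Their surfaces have knot group $\mathbb Z/2$, and the double branched covers have odd, definite, non-diagonalizable forms of rank $h$. There are no such forms for $h\le8$. Moreover, for $h\le5$ every surface with knot group $\mathbb Z/2$ is unknotted, by work of Lawson, Conway–Orson–Powell and Pencovitch (see [CG, §1.1]). To my knowledge, no non-smoothable example with $h\le 8$ was known.

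We settle the problem for all nonorientable surfaces.

**Theorem A.** *For every $h\ge1$ there are infinitely many non-smoothable locally flat surfaces $F\cong\#^h\mathbb{RP}^2$ in $S^4$, with pairwise non-isomorphic knot groups. The exterior of $F$ admits no smooth structure, although it does after one connected sum with $S^2\times S^2$.*

The same algebra gives an orientable result. By Conway and Orson [CO], locally flat spheres in $\mathbb{CP}^2$ with abelian knot group are standard.

**Theorem B.** *There are infinitely many inequivalent non-smoothable, null-homologous, locally flat 2-spheres in $\mathbb{CP}^2$.*

The surfaces in Theorem A have extremal normal Euler number $\pm2h$. We do not settle the case of orientable surfaces in $S^4$.

**Method.** The key idea comes from Friedl, Hambleton, Melvin and Teichner [FHMT]. A definite form over a group ring can be standard over $\mathbb Z$ and yet be non-standard in a finite cover. One detects this by shortening the pulled-back characteristic vector. Their form has rank four, and surgery on their manifold gives a sphere as in Theorem B in $\#^4\mathbb{CP}^2$.

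There are two obstacles to applying this to a projective plane. First, only rank one is available. Lemma 3.1 deals with this. Second, the larger branched covers of $S^4$ are indefinite. We arrange that the knot group contains a central peripheral element $z$ which is *not* the meridian. We then fill in covers of the exterior along $z$, as in the Price twist [Pr]. The $(-1)$-eigenspace of $z$ on second homology is definite, so the Real Seiberg–Witten analogue of Donaldson's theorem applies.

The smooth model in §5 is a kind of rim surgery [FS]. For $h=1$ it is a variant of the irreducible projective plane of Hughes, Kim, Miller and Nahm [HKMN], who use the same link and a similar braid mapping torus. Realizing a form stably and then destabilizing is also the strategy of [CG].

## 2. Results used

We write $\lambda$ for the equivariant intersection form, with $\lambda(au,bv)=a\lambda(u,v)\bar b$. A *hyperbolic pair* $w_1,w_2$ satisfies $\lambda(w_i,w_i)=0$ and $\lambda(w_1,w_2)=1$.

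**(F) Hyperbolic embedding** ([FQ]; [PRT, Theorem 2.3]). Let $W$ be a connected oriented topological 4-manifold, possibly with boundary, with solvable fundamental group. Given a hyperbolic pair in $\pi_2W$, there is a homeomorphism $W\cong W'\#(S^2\times S^2)$ identifying $\pi_2W'$ with the orthogonal complement of the pair. (The self-intersection hypothesis in [PRT] is automatic for oriented manifolds.)

**(E) Elkies' theorem** [El]. A definite unimodular lattice of rank $r$ is diagonal if and only if every characteristic vector $\xi$ has $|\xi^2|\ge r$.

**(R) The Real Donaldson theorem.** Let $\iota$ be a smooth orientation-preserving involution of a closed connected oriented smooth 4-manifold $X$, with fixed set a nonempty surface. Suppose $\iota$ acts trivially on $H^1(X;\mathbb R)$ and its $(-1)$-eigenspace in $H^2(X;\mathbb R)$ is negative definite. Let $\mathfrak s$ be a spin$^c$ structure with $\iota^*\mathfrak s\cong\bar{\mathfrak s}$, and put
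$$d(\mathfrak s)=\tfrac18\bigl(c_1(\mathfrak s)^2-\operatorname{sign}X\bigr).$$
Then $d(\mathfrak s)\le0$, provided that $b_1(X)=0$ [KMT, Theorem 1.1] or that $d(\mathfrak s)$ is even [Ba, Propositions 1.9(2) and 2.2].

We also use Freedman's classification and the uniqueness of normal bundles [FQ, §§10.1, 9.3]. By the latter, the exterior of a smoothable surface admits a smooth structure. Since homeomorphisms of 3-manifolds are isotopic to diffeomorphisms, we may assume that this structure induces any given smooth structure on the boundary.

Throughout, $q$ is a prime with $q\equiv1\pmod{12}$, and
$$n=3q,\qquad k=\frac{q+2}{3}\ge5,\qquad\text{so that}\quad 1+kn=(q+1)^2 .$$
The smallest case is $(q,n,k)=(13,39,5)$.

## 3. An algebraic lemma

Let $\Gamma$ be a group with a normal cyclic subgroup $C$ of order $n$, and put $N=\sum_{g\in C}g$. Let $(W_0,\lambda)$ be a hermitian $\mathbb Z\Gamma$-module that is torsion-free as an abelian group. Let $W$ be the orthogonal sum of $W_0$ and the free module on a hyperbolic pair $f_1,f_2$. Congruences in this section are modulo $q$.

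**Lemma 3.1.** *Let $\sigma\in W_0$. Suppose there are an idempotent $\varepsilon=\bar\varepsilon\in\mathbb F_q\Gamma$ and $a\in\mathbb F_q^\times$ with $\varepsilon\sigma\equiv\sigma$ and $\lambda(\sigma,\sigma)\equiv2a\varepsilon$. Suppose also that either*

1. *some $\sigma'\in W_0$ satisfies the same two congruences, and $\lambda(\sigma,\sigma')\equiv0$; or*
2. *$\varepsilon$ is central, and some $s\in\Gamma$ acts on $C$ by inversion.*

*Then $W$ contains a hyperbolic pair and an element $v$ orthogonal to it, with*
$$\lambda(v,v)=(1+kN)\,\lambda(\sigma,\sigma).$$
*Every element of $\mathbb Z\Gamma$ that annihilates $\sigma$ also annihilates $v$.*

*Proof.* Let $N_3$ and $N_q$ be the sums over the subgroups of $C$ of orders $3$ and $q$. They are central and self-conjugate, and $N=N_3N_q$. In $\mathbb F_q\Gamma$ consider the self-conjugate idempotents $e=N_3/3$ and $\kappa=(1-e)\varepsilon$.

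*Step 1. There is an isometry $\Phi$ of $W$ with*
$$\Phi f_i\equiv f_i,\qquad \Phi\sigma\equiv(2e-1)\sigma. \tag{1}$$

Given $y\in W_0$ and $\beta$ with $\beta+\bar\beta=\lambda(y,y)$, the Eichler transformation $E_1(y,\beta)$ is the isometry
$$f_1\mapsto f_1,\qquad f_2\mapsto f_2+y-\beta f_1,\qquad u\mapsto u-\lambda(u,y)f_1\quad(u\in W_0).$$
Define $E_2(y,\beta)$ by exchanging $f_1$ and $f_2$.

Every such transformation of $W/qW$ lifts to $W$. Indeed, lift $y$ to $Y\in2W_0$, lift $\beta/2$ to $K\in\mathbb Z\Gamma$, and use the parameters $Y$ and $\frac12\lambda(Y,Y)+K-\bar K$. So we may work modulo $q$.

Suppose that $\kappa y=y$, and that $\beta$ is a unit of the ring $\kappa\,\mathbb F_q\Gamma\,\kappa$ commuting with $\bar\beta$. Put
$$T_y=E_1(\bar\beta\beta^{-1}y,\ \beta)\circ E_2(\beta^{-1}y,\ \bar\beta^{-1})\circ E_1(y,\beta).$$
Substitution shows that $T_y$ fixes $(1-\kappa)f_i$, and that
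$$T_y(\kappa f_1)=-\bar\beta^{-1}f_2,\qquad T_y(\kappa f_2)=-\beta f_1,\qquad T_y(u)=u-\lambda(u,y)\beta^{-1}y .$$
Thus $T_y(y)=-\bar\beta\beta^{-1}y$, and the action on $f_1,f_2$ depends only on $\beta$.

Take $y=\kappa\sigma$, so that $\lambda(y,y)=2a\kappa$. We choose $\beta$ and a second vector $y'$ of the same norm.

* In case 1, take $y'=\kappa\sigma'$ and $\beta=a\kappa$. Then $T_y(y)=-y$ and $T_{y'}(y)=y$.
* In case 2, let $g\in C$ have order 3. Since $3$ is a square modulo $q$, we can put $j=(g-g^{-1})/\sqrt3$. Then $\bar j=-j$, $j^2=e-1$ and $s^{-1}js=-j$. Take $y'=sy$ and $\beta=a\kappa(1+j)$. We have $\beta\bar\beta=2a^2\kappa$ and $-\bar\beta\beta^{-1}=\kappa j$. Hence $T_y(y)=jy$ and $T_{y'}(y)=s^{-1}jsy=-jy$.

In both cases $T_{y'}^{-1}T_y$ negates $y$ and fixes $f_1$, $f_2$ and $e\sigma$. Since $\sigma\equiv e\sigma+y$, a lift $\Phi$ of it satisfies (1).

*Step 2.* Put $\theta=kN_3-1$. Then $\theta\equiv2e-1$ and $\theta^2=1+kqN_3$. By (1), $\theta\Phi\sigma\equiv\sigma$.

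Let $e_q=N_q/q$, a central self-conjugate idempotent of $\mathbb Q\Gamma$. Then $\Psi=(1-e_q)\,\mathrm{id}+e_q\Phi$ is an isometry of $W\otimes\mathbb Q$. Put $\vartheta=1-e_q+e_q\theta$ and
$$w_i=\Psi f_i=f_i+N_q\frac{\Phi f_i-f_i}{q},\qquad v=\Psi(\vartheta\sigma)=\sigma+N_q\frac{\theta\Phi\sigma-\sigma}{q}.$$
These elements lie in $W$. The pair $w_1,w_2$ is hyperbolic and orthogonal to $v$. The element $\vartheta$ is central and self-conjugate, with $\vartheta^2=1+kN$. The two assertions about $v$ follow. ∎

## 4. Proof of Theorem B

The 2-twist spin of the torus knot $T(2,n)$ has group $\Gamma=C\rtimes\langle s\rangle$, where $C=\mathbb Z/n$ and the meridian $s$ acts by inversion [Ze]. Let $M_0$ be the result of surgery on this 2-knot. It has fundamental group $\Gamma$, Euler characteristic $0$ and signature $0$.

Let $\sigma\in\pi_2(M_0\#\mathbb{CP}^2)$ be the class of a line. Apply Lemma 3.1(2) with $\varepsilon=1$, and then apply (F) to $M_0\#\mathbb{CP}^2\#(S^2\times S^2)$. We obtain a closed manifold $M'$ with fundamental group $\Gamma$, with $\chi=\operatorname{sign}=1$, and with zero Kirby–Siebenmann invariant. It has a class $v\in\pi_2M'$ with $\lambda(v,v)=1+kN$.

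Since $H_1(M')=\mathbb Z$, we have $H_2(M')=\mathbb Z$, and a generator $\xi$ is dual to $w_2(M')$ modulo 2. The image of $v$ in $H_2(M')$ has square $1+kn=(q+1)^2$. Choose the sign of $\xi$ so that this image is $(q+1)\xi$.

The $n$-fold cover $\Pi\colon M''\to M'$ with fundamental group $\langle s\rangle$ has $b_1=1$ and $\chi=\operatorname{sign}=n$. It is therefore positive definite of rank $n$. The image $v''$ of $v$ in $H_2(M'')$ has square $1+k$. So the characteristic vector $\Pi^*\xi-2v''$ has square
$$n-4(q+1)+4(1+k)<n .$$
By (E) and Donaldson's theorem that smooth closed definite 4-manifolds have diagonal forms [Do], $M'$ has no smooth structure.

The element $s$ normally generates $\Gamma$. Surgery on a loop representing it therefore turns $M'$ into $\mathbb{CP}^2$, by Freedman's classification. The belt sphere has trivial normal bundle, so it is null-homologous. A smooth structure on its exterior would extend over $S^1\times D^3$ to $M'$, so the sphere is not smoothable. Its knot group $\Gamma$ determines $q$. ∎

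## 5. A smooth model

Fix $h\ge1$.

### 5.1 Standard surfaces

Let $P\subset S^4$ be the branch set of the quotient of $\overline{\mathbb{CP}}{}^2$ by complex conjugation. We use the following classical facts (see [Pr] for the first).

* The boundary of a tubular neighbourhood of $P$ is $Q=S^3/Q_8$. It has three circle fibrations over $\mathbb{RP}^2$, whose fibres represent the three nonzero elements of $H_1(Q)=(\mathbb Z/2)^2$. Orientation-preserving diffeomorphisms permute them transitively. One of them is the normal circle bundle of $P$.
* The exterior $B$ of $P$ has $\pi_1B=\mathbb Z/2$. Its double cover is a neighbourhood of a conic, a sphere of square $-4$ whose orientation is reversed by the deck involution.
* The fixed $\mathbb{RP}^2\subset\overline{\mathbb{CP}}{}^2$ has normal Euler number $+1$.

Let $F_0=\#^hP$, with exterior $E_0$ and normal circle bundle $p\colon Y=\partial E_0\to F_0$. Then $\chi(E_0)=h$, and $\pi_1E_0=\langle t\mid t^2\rangle$, where $t$ is the fibre of $p$.

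The manifold $E_0$ consists of $h$ copies of $B$, glued along $h-1$ solid tori in their boundaries. The boundaries $T_i\subset Y$ of these solid tori are unions of fibres. Their meridians $\delta_i\subset T_i$ project to separating circles in $F_0$. Cutting $Y$ along the $T_i$ and Dehn filling along the $\delta_i$ gives $h$ copies of $Q=\partial B$.

### 5.2 Removing a rim surface

Choose a simple closed curve $\gamma\subset F_0$ dual to $w_1(F_0)$. It is one-sided exactly when $h$ is odd. Attach a collar $Y\times[0,2]$ to $E_0$, and let $R=p^{-1}(\gamma)\times\{1\}$. This is a Klein bottle for odd $h$ and a torus for even $h$.

Let $M$ be the complement of an open tubular neighbourhood of $R$, taken to be the preimage of $(\text{a band around }\gamma)\times(\frac12,\frac32)$. One boundary component of $M$ is $Y\times\{2\}$, which we again call $Y$.

The other component $Z$ is the mapping torus of $(-1)^h\,\mathrm{id}$ on a torus. The group of this torus is generated by $t$ and the meridian $\mu$ of $R$. Let $s$ be a section loop of $Z$ lying at level $\frac12$. Replacing $s$ by $st$ if necessary, we arrange that $s$ is trivial in $\pi_1E_0$, and we take $s$ as the zero section.

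Pushing down the collar retracts $M$ onto the union of $E_0\cup (Y\times[0,\frac12])$ and $Z$. These two pieces meet in a thickened copy of $R$, whose group is generated by $s$ and $t$. By van Kampen's theorem, $\pi_1M=\pi_1Z/\langle\!\langle s,t^2\rangle\!\rangle$. Hence
$$\pi_1M=\langle t\rangle\times\langle\mu\rangle,$$
where $t$ has order 2, and $\mu$ has order 2 for odd $h$ and infinite order for even $h$.

For a generic loop $\ell\subset Y$, the annulus $\ell\times[0,2]$ meets $R$ once for each crossing of $p(\ell)$ with $\gamma$. Thus
$$[\ell\times2]=[\ell\times0]\,\mu^{r}\ \text{ in }\pi_1M,\qquad [\ell\times 0]\in\langle t\rangle,\qquad r\equiv w_1(F_0)[p(\ell)]\pmod 2. \tag{2}$$

Now rename the generators:
$$(m,z)=(\mu,t)\ \text{ if }h=1,\qquad (m,z)=(t,\mu)\ \text{ if }h\ge2,\qquad l=mz .$$
If $h=1$, then $\pi_1Y=Q_8$ maps onto $\pi_1M$ by (2), so one of the three fibrations of $Y$ has fibre mapping to $m$. If $h\geq2$, the fibre of $p$ maps to $m$. In either case we call this the *$m$-fibration* of $Y$. Its base is $\#^h\mathbb{RP}^2$.

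### 5.3 Adding a dihedral group

Let $X_K$ be the exterior of $T(2,n)\subset S^3$. Write a thickened fibre of $Z$ as $S^1_z\times S^1_m\times I$. Attach $S^1_z\times X_K$ to $M$ along it, identifying $S^1_m\times I$ with a meridional annulus in $\partial X_K$. Call the result $U$.

The quotient of $\pi_1X_K$ by the square of the meridian is dihedral of order $2n$. Hence
$$\Gamma:=\pi_1U=\langle z\rangle\times\langle x,m\mid x^n,\ m^2,\ (mx)^2\rangle, \tag{3}$$
where $z$ has order 2 for odd $h$ and infinite order for even $h$.

We have $\partial U=Y\sqcup Z'$, where $Z'$ is again the mapping torus of $(-1)^h\,\mathrm{id}$ on $S^1_z\times S^1_m$. Its zero section differs from $s$ by the longitude of the knot. The longitude lies in the second derived subgroup of $\pi_1X_K$, so the zero section is still trivial in $\Gamma$.

The conics in the $h$ copies of $B$ give classes $\sigma_1,\dots,\sigma_h\in\pi_2U$ with
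$$t\sigma_i=-\sigma_i,\qquad\lambda(\sigma_i,\sigma_i)=-4(1-t),\qquad \lambda(\sigma_i,\sigma_j)=0\quad(i\ne j). \tag{4}$$

### 5.4 Capping off $Z'$

For odd $h$ we need the following automorphism.

**Lemma 5.1.** *There are an automorphism $\psi$ of the free group $\langle a,b,c\rangle$ and a homomorphism $\rho$ from this group to $SL_2(\mathbb F_8)$ such that:*

* *$\psi(abc)=(abc)^{-1}$, and $\psi$ sends each of $a,b,c$ to a conjugate of its own inverse;*
* *$\rho(a),\rho(b),\rho(c)$ have order 3, $\rho(abc)$ has order 2, and $\rho\psi=\rho$.*

*Proof.* Put $r=ab$, and define an automorphism $\psi_1$ by
$$\psi_1(a)=c^{-1},\qquad\psi_1(b)=ra^{-1}r^{-1},\qquad\psi_1(c)=r^2b^{-1}r^{-2}.$$
It is the composite of the cube of a braid generator with the reflection $(a,b,c)\mapsto(c^{-1},b^{-1},a^{-1})$. It inverts $abc$.

Write $\mathbb F_8=\mathbb F_2(\alpha)$ with $\alpha^3=\alpha+1$, and set
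$$\rho(a)=\begin{pmatrix}1&\alpha^6\\ \alpha&0\end{pmatrix},\qquad \rho(b)=\begin{pmatrix}\alpha&\alpha\\ \alpha^4&\alpha^3\end{pmatrix},\qquad \rho(c)=\begin{pmatrix}\alpha^2&\alpha\\ \alpha^2&\alpha^6\end{pmatrix}.$$
Each has trace 1 and determinant 1, hence order 3. Moreover
$$\rho(r)=\begin{pmatrix}1&\alpha^4\\ \alpha^2&\alpha^2\end{pmatrix},\qquad\rho(abc)=J:=\begin{pmatrix}1&1\\0&1\end{pmatrix}.$$

Let $\Theta$ be the automorphism of $SL_2(\mathbb F_8)$ that squares all entries and then conjugates by $J$. Direct multiplication gives
$$\Theta\rho(a)=\begin{pmatrix}\alpha^6&\alpha\\ \alpha^2&\alpha^2\end{pmatrix}=\rho\psi_1(a),\qquad \Theta\rho(b)=\begin{pmatrix}\alpha^4&\alpha^5\\ \alpha&\alpha^5\end{pmatrix}=\rho\psi_1(b).$$
Both $\Theta\rho$ and $\rho\psi_1$ send $abc$ to $J$, so they are equal. Since $\Theta^3$ is conjugation by $J$, the automorphism $\psi(g)=(abc)\,\psi_1^3(g)\,(abc)^{-1}$ has the required properties. ∎

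We define a Seifert manifold $S$ with torus boundary and fibre $z$, an element $\partial\in\pi_1(\partial S)$, and a diffeomorphism $\varphi$ of $S$.

*For odd $h$.* Take the product of a disc with three holes and $S^1_z$. Dehn fill the three inner boundary tori so that
$$\pi_1S=\langle a,b,c,z\mid z\text{ central},\ a^3=b^3=c^3=z^2\rangle,\qquad\partial=abc .$$
By Artin's characterization of braid automorphisms, $\psi$ is induced by an orientation-reversing diffeomorphism of the holed disc that reflects the outer boundary. Its product with a reflection of $S^1_z$ preserves the filling slopes. This product therefore extends to an orientation-preserving diffeomorphism $\varphi$ of $S$.

*For even $h$.* Use a disc with two holes, take $\varphi=\mathrm{id}$, and fill so that
$$\pi_1S=\langle a,b,z\mid z\text{ central},\ a^3=b^5=z^2\rangle,\qquad\partial=ab .$$

In both cases $\varphi$ restricts to $(-1)^h\,\mathrm{id}$ on $\partial S$. Glue its mapping torus $S_\varphi$ to $Z'$, matching the zero sections and sending $z\mapsto z$, $\partial\mapsto l$. The result $E=U\cup S_\varphi$ is a smooth oriented 4-manifold with boundary $Y$. All pieces removed or added, and all gluing regions, have Euler characteristic zero. So $\chi(E)=h$.

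### 5.5 The fundamental group

The zero section is trivial in $\Gamma$. By van Kampen's theorem, $\pi=\pi_1E$ has generators $z,m,x,a,b$, together with $c$ if $h$ is odd. The relations are
$$z\text{ central},\qquad x^n=m^2=(mx)^2=1,\qquad\partial=mz,$$
together with
$$\begin{aligned}&z^2=a^3=b^3=c^3=1,\quad\psi(g)=g\ \ (g=a,b,c)&&\text{for odd }h,\\ &a^3=b^5=z^2&&\text{for even }h.\end{aligned}$$

Using the generator $l$ in place of $m$, we get
$$\bar\pi:=\pi/\langle z^2\rangle=\langle z\mid z^2\rangle\times G,\qquad G=G_0*_{\partial=l}A,\qquad A=\langle x,l\mid x^n,\ l^2,\ (lx)^2\rangle .$$
Here $G_0=\langle a,b,c\mid a^3,b^3,c^3,(abc)^2,\ \psi(g)=g\rangle$ for odd $h$, and $G_0=\langle a,b\mid a^3,b^5,(ab)^2\rangle\cong A_5$ for even $h$.

**Lemma 5.2.**

1. *The element $m$ normally generates $\pi$.*
2. *There is a finite transitive $G$-set on which $A$ acts freely.*

*Proof.* (1) Set $m=1$. Then $x=1$ because $n$ is odd, and $\partial=z$ is central.

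For even $h$ the quotient is abelian, with relations $3a=5b=2a+2b$. These force $a=b=0$.

For odd $h$ the quotient is a central extension of a quotient of the Euclidean $(3,3,3)$ triangle group, so it is solvable. It is generated by $a,b,c$, each of which has order dividing 3 and is conjugate to its inverse. So it is also perfect, and hence trivial.

(2) The group $G_0$ has a finite quotient $H$ in which $\partial$ has order 2. For odd $h$ this follows from Lemma 5.1. Let $H$ and $A$ each act freely on a set of size $|H||A|$. Both $\partial$ and $l$ act as fixed-point-free involutions, so they agree after conjugating one of the actions. This defines an action of $G$. Take any orbit. ∎

## 6. Construction of the surfaces

Apply Lemma 3.1 to the group $\Gamma$ in (3), with $C=\langle x\rangle$. Take $W_0=(\mathbb Z\Gamma/\mathbb Z\Gamma(1+t))^h$ with the form (4); it maps to $\pi_2U$ preserving $\lambda$. Take $\sigma=\sigma_1$, $\varepsilon=(1-t)/2$, and $-4$ for the scalar in the lemma.

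* If $h\ge2$, case 1 holds with $\sigma'=\sigma_2$.
* If $h=1$, case 2 holds, because $t=z$ is central and $m$ inverts $C$.

Since $\Gamma$ is solvable, (F) gives a topological manifold $U'$ with
$$U'\#(S^2\times S^2)\cong U\#(S^2\times S^2).$$
This homeomorphism identifies the boundaries and the fundamental groups of $U$ and $U'$. There is a class $v\in\pi_2U'$ with
$$tv=-v,\qquad\lambda(v,v)=-4(1-t)(1+kN). \tag{5}$$

Put $E'=U'\cup S_\varphi$. Then $\partial E'=Y$, $\pi_1E'=\pi$ and $\chi(E')=h$. Also $E'\#(S^2\times S^2)$ is homeomorphic to the smooth manifold $E\#(S^2\times S^2)$.

Attach to $E'$ the disc bundle of the $m$-fibration, and let $F\cong\#^h\mathbb{RP}^2$ be its zero section. The resulting closed manifold is simply connected by Lemma 5.2(1), and it has Euler characteristic $h+(2-h)=2$. By Freedman's theorem it is homeomorphic to $S^4$. Thus $F\subset S^4$ is a locally flat surface with exterior $E'$.

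The groups $\pi=\pi(q)$ fall into infinitely many isomorphism classes. By Lemma 5.2(2), $\pi(q)$ has a finite quotient $H$ in which $x$ has order $3q$. If $q'\nmid|H|$, the homomorphisms $\pi(q')\to H$ correspond exactly to those homomorphisms $\pi(q)\to H$ that kill $x^3$. So there are strictly fewer of them, and $\pi(q')\not\cong\pi(q)$.

To finish the proof of Theorem A, it remains to show that $E'$ has no smooth structure.

## 7. The obstruction

Suppose that $E'$ is smooth.

### Step 1. Splitting the boundary

For each $i\le h-1$, attach $S^1\times D^2\times I$ to $E'$ along a neighbourhood $T_i\times I\subset Y$. Identify $S^1$ with the fibre and $\partial D^2$ with $\delta_i$. Call the resulting smooth manifold $L$; for $h=1$ it is just $E'$. Its boundary consists of $h$ copies of $Q$, each oriented as $\partial B$, and $\chi(L)=h$.

Filling in $\partial L$ with the disc bundles of the $m$-fibrations gives the result of surgery on $h-1$ circles in $S^4$, namely the separating circles on $F$. These disc bundles have no rational second homology, so $\operatorname{sign}L=0$.

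We have $\pi_1L=\pi/\langle\!\langle\delta_i\rangle\!\rangle$. By (2), each $\delta_i$ is an even power of $\mu$. Hence $\pi\to\bar\pi$ factors through $\pi_1L$.

Also by (2), the group of each boundary component maps onto a conjugate of $\langle m,z\rangle\cong(\mathbb Z/2)^2$ in $\bar\pi$. So one of its three fibrations has fibre mapping to $z$. Call it the *$z$-fibration*.

### Step 2. Closed manifolds with involution

Let $\Omega$ be a finite transitive $G$-set, and put $D=|\Omega|$. The $\bar\pi$-set $\{\pm1\}\times\Omega$ defines a connected cover $L_\Omega\to L$. The central element $z$ gives a deck involution $\iota$.

The $z$-fibrations lift to circle fibrations of $\partial L_\Omega$. Their fibres double cover the $z$-fibres, and $\iota$ acts antipodally on each of them. Fill in the associated disc bundles and extend $\iota$ linearly. This gives a closed smooth manifold $X_\Omega$ with an involution whose fixed set is the union of the zero sections.

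Write $X_1$ for the case where $\Omega$ is a point. There is an equivariant **unbranched** covering $\Pi\colon X_\Omega\to X_1$ of degree $D$.

**Claim 1.** *The signature of $X_\Omega$ is $-hD$. The involution acts trivially on $H^1(X_\Omega;\mathbb R)$. Its $(-1)$-eigenspace in $H^2(X_\Omega;\mathbb R)$ is negative definite of rank $hD$.*

Use superscripts $\pm$ for the eigenspaces of $\iota$. By the symmetry of the three fibrations of $Q$, each filling in $X_1$ is an equivariant oriented copy of a neighbourhood of $\mathbb{RP}^2\subset\overline{\mathbb{CP}}{}^2$. Thus $\chi(X_1)=3h$, and the fixed set consists of $h$ projective planes of normal Euler number $+1$.

The $G$-signature theorem gives $\operatorname{sign}^+-\operatorname{sign}^-=h$. Since $\operatorname{sign}^+=\operatorname{sign}L=0$, we get $\operatorname{sign}X_1=-h$.

Pass to the covering. The manifold $X_\Omega$ has Euler characteristic $3hD$ and signature $-hD$. Its fixed set has Euler characteristic $hD$ and total normal Euler number $hD$. The Lefschetz and $G$-signature formulas give
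$$\chi^-=\tfrac12(3hD-hD)=hD,\qquad\operatorname{sign}^-=\tfrac12(-hD-hD)=-hD .$$

The action of $\iota$ on $H_1(L_\Omega)$ is conjugation by $z$, which is trivial because $z$ is central in $\pi_1L$. So $\iota$ acts trivially on the quotient $H_1(X_\Omega)$, and by duality $b_1^-=b_3^-=0$. Hence $b_2^-=\chi^-=hD$. This proves Claim 1.

### Step 3. The lattice of $X_1$

Let $\pi^+$ be the kernel of $\pi\to\bar\pi\to\langle z\rangle$. Since $z$ is central, $\pi/\pi^+=\mathbb Z/2$ acts trivially on $H_1(\pi^+)$. The five-term exact sequence reads
$$0=H_2(\mathbb Z/2)\to H_1(\pi^+)\to H_1(\pi)\to\mathbb Z/2\to0 .$$
By Lemma 5.2(1), $H_1(\pi)=\mathbb Z/2$, so $H_1(\pi^+)=0$. Since $\pi_1X_1$ is a quotient of $\pi^+$, we get $H_1(X_1)=0$. Hence $\Lambda=H^2(X_1;\mathbb Z)$ is a unimodular lattice. Let $\Lambda_\pm$ be the eigenlattices of $\iota$.

**Claim 2.** *We have $\Lambda=\Lambda_+\oplus\Lambda_-$, where $\Lambda_+$ is even and $\Lambda_-\cong\langle-1\rangle^h$.*

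For $h=1$ this is immediate, since $\Lambda=\Lambda_-$ has rank one.

In general, $X_1$ and its fixed set both have total mod 2 Betti number $3h$. By Smith theory [Br, Chapter VII, Theorem 1.6], $\iota$ acts trivially on $\Lambda/2\Lambda$. The projections $(1\pm\iota)/2$ are therefore integral, and $\Lambda=\Lambda_+\oplus\Lambda_-$.

Let $\zeta\in\Lambda_+$. Since $H^1(X_1;\mathbb Z)=0$ and $H^3(\mathbb Z/2;\mathbb Z)=0$, it lifts to an integral Borel cohomology class $\tilde\zeta$. Write $H^*(B\mathbb Z/2;\mathbb F_2)=\mathbb F_2[\tau]$. On a fixed projective plane $P_i$, the integral Künneth formula shows that $\tilde\zeta$ reduces modulo 2 to $\zeta|_{P_i}+\epsilon_i\tau^2$, for some $\epsilon_i\in\mathbb F_2$. Its square is $\epsilon_i\tau^4$.

Let $w_1,w_2$ be the Stiefel–Whitney classes of the normal bundle of $P_i$. The mod 2 localization formula gives
$$\zeta^2\equiv\sum_i\int_{P_i}\frac{\epsilon_i\tau^4}{\tau^2+w_1\tau+w_2}=\sum_i\epsilon_i\,(w_1^2+w_2)[P_i]=0 .$$
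The last equality holds because $w_1=w_1(P_i)$ and the normal Euler number is odd. So $\Lambda_+$ is even.

Consequently every characteristic vector $\xi$ of $\Lambda_-$ is characteristic for $\Lambda$. It determines a unique spin$^c$ structure $\mathfrak s_\xi$, and $\iota^*\mathfrak s_\xi\cong\bar{\mathfrak s}_\xi$. By Claim 1 and (R), $\xi^2\le-h$. By (E), $\Lambda_-$ is diagonal. This proves Claim 2.

### Step 4. A short characteristic vector in the cover

Choose $\Omega$ as in Lemma 5.2(2), and identify homology with cohomology by Poincaré duality.

The group $\langle z\rangle\times A\subset\bar\pi$ is the image of $\pi_1U'$, and it acts freely on $\{\pm1\}\times\Omega$. So $X_\Omega$ contains a copy $\hat U$ of the regular cover of $U'$ with this deck group. On $\hat U$, the involution $\iota$ acts as $z$.

Let $\hat v\in H_2(\hat U;\mathbb Z)$ be the image of $v$, and put
$$y=(1+l)\hat v .$$
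In the deck group, $t$ is $z$ or $zl$, and $l^2=1$. Since $t\hat v=-\hat v$, we get $\iota_*y=-y$ integrally.

By (5), the equivariant self-pairing of $y$ is $-8(1-z)(1+l)(1+kN)$. Its coefficient at the identity is
$$y\cdot y=-8(1+k). \tag{6}$$

Let $\bar v\in\Lambda$ be the image of $v$. Then $\Pi_*y=2\bar v$, so $\bar v\in\Lambda_-$. Its square is the sum of the coefficients of $-4(1-t)(1+kN)$ at the elements of $A$. Since $t\notin A$,
$$\bar v\cdot\bar v=-4(1+kn)=-4(q+1)^2 .$$

In a diagonal basis of $\Lambda_-$, choose the signs in $\xi=(\pm1,\dots,\pm1)$ so that
$$\xi\cdot\bar v=\sum_i|\bar v_i|\ \ge\ \Bigl(\sum_i\bar v_i^2\Bigr)^{1/2}=2(q+1). \tag{7}$$
The number $\xi\cdot\bar v$ is even, because $\xi$ is characteristic and $\bar v\cdot\bar v$ is even.

Let $\mathfrak s$ be the spin$^c$ structure $\Pi^*\mathfrak s_\xi$ twisted by $y$. Then $\iota^*\mathfrak s\cong\bar{\mathfrak s}$ and $c_1(\mathfrak s)=\Pi^*\xi+2y$. By (6),
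$$c_1(\mathfrak s)^2=-hD+8\,\xi\cdot\bar v-32(1+k).$$
Using $\operatorname{sign}X_\Omega=-hD$, inequality (7), and $q+1=3k-1$, we obtain
$$d(\mathfrak s)=\xi\cdot\bar v-4(1+k)\ \ge\ 2k-6\ >\ 0 .$$
This number is even. By Claim 1, it contradicts (R).

Hence $E'$ has no smooth structure, and $F$ is not smoothable. This completes the proof of Theorem A. ∎
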